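\documentclass[10pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Car}{\mathcal{C}}
\newcommand{\bits}{\{0,1\}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\numberwithin{equation}{section}

\title{\bf Nearly MDS codes with quasi-linear decoding from an optimal tower of
function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent
Fix a relative distance $\delta$. For every alphabet size $q$ we construct codes of
rate at least $1-\delta-O(1/\log q)$ that are encoded, and decoded up to half the
designed distance, in deterministic quasi-linear time. Thus an alphabet of size
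$2^{O(1/\varepsilon)}$ suffices to come within $\varepsilon$ of the Singleton bound, as
for random codes. The best previous bound with a decoder of comparable speed was
$2^{O(\varepsilon^{-3}\log(1/\varepsilon))}$. The codes are stacks of cosets of
algebraic geometric codes on a tame optimal tower.
\end{abstract}

\noindent
MSC2020 Subject Classification Numbers: 14G50, 14H05, 94B27, 94B35.

\section{Introduction}

Riemann-Roch spaces on towers of function fields are computed in order to obtain long
codes that have good parameters and fast algorithms. For construction and encoding much
is known: bases are computed in \cite{Shum} and \cite{NOQ}, subquadratic encoding is
achieved in \cite{NW}, and quasi-linear encoding in \cite{Li1}. Decoding is much slower.
On a good tower, the known algorithms need at least quadratic time to correct a constant
fraction of errors (see \cite{NW}, \cite{Li1}, \cite{Li2}). In this paper we show how
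to use the minimum distance of algebraic geometric codes without ever running an
algebraic geometric decoder.

All logarithms are to base $2$. A code of length $N$ over an alphabet with $q$ letters
has rate $R$ if it has $q^{RN}$ words. If its relative distance is $\delta$, we call
$\varepsilon=1-R-\delta$ its \emph{gap} to the Singleton bound. We keep $\delta$ fixed and
ask how large $q$ must be for arbitrarily long codes with gap $\varepsilon$. The
Gilbert-Varshamov bound gives:
$$R\geq 1-\delta-\frac{h_2(\delta)}{\log q},$$
where $h_2$ is the binary entropy function, and so $q=2^{O(1/\varepsilon)}$. Optimal
towers give $q=O(1/\varepsilon^2)$, by the Tsfasman-Vl\u{a}du\c{t}-Zink bound (see
\cite{Stichtenoth}).

Much larger alphabets have been needed when one also wants to correct $\delta N/2$ errors
in linear or quasi-linear time. Building on \cite{AEL}, Guruswami and Indyk \cite{GI}
obtained $q=2^{O(\varepsilon^{-4}\log(1/\varepsilon))}$, and Roth and Skachek \cite{RS}
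obtained:
$$q=2^{O(\varepsilon^{-3}\log(1/\varepsilon))}.$$
This is the best published dependence on $\varepsilon$ that we know of. It corresponds to
a gap of order $(\log\log q/\log q)^{1/3}$.

We work with the tower over $\F_{p^2}$, $p$ odd, given by the equations:
$$x_{j+1}^2=\frac{x_j^2+1}{2x_j}.$$
It is optimal by \cite{GSR}, and its one point Riemann-Roch spaces are the subject of
\cite{NOQ}. Our main result, Theorem \ref{ThMain}, gives codes with:
$$R\geq 1-\delta-\frac{c}{\log q},\qquad c=c(\delta),$$
for every $q$ and every large $N$. They are constructed, encoded, and decoded from
$\delta N/2$ errors in deterministic quasi-linear time. So fast decoding is compatible
with the order of the Gilbert-Varshamov gap, at every rate. The same holds for list
decoding up to any fixed radius below $\delta$.

The idea is to divide each letter into layers. Layer $i$ is a word in a coset of an
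algebraic geometric code over $\F_{p_i^2}$, and the coset depends only on the layers
above it. Any such choice of cosets preserves the rate and the designed distance. Hence
the syndrome of layer $i$, which is a fraction $\delta$ of that layer, is free storage.
We store in it a \emph{sketch} of layer $i+1$, that is, side information from which that
layer can be list decoded quickly. For $\delta N/2$ errors, a fraction slightly above
$\delta/2$ of a layer is enough for its sketch. So each layer can unlock a larger one.
Only the sketch of the first layer has to be paid for, and it costs a bounded number of
bits per letter. The genus costs $O(\log p_i/p_i)$ bits per letter in layer $i$, and
these costs have a bounded sum because the primes $p_i$ grow.

Some limits of the result should be stated. We do not reach the
Tsfasman-Vl\u{a}du\c{t}-Zink bound, for which quasi-linear decoding remains open. Our
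constant $c$ is much larger than $h_2(\delta)$. Unlike the codes of \cite{GI} and
\cite{RS}, ours are not additive, and the running times carry logarithmic factors.

Protecting syndromes by an auxiliary code is a familiar device (see \cite{RS}), and so is
chaining blocks so that each helps to decode the next (see \cite{HU}). What is new here,
as far as we know, is the combination of nearly MDS cosets with list decoding sketches
along growing layers. The sketches are assembled from known list decoding techniques,
which are credited where they are used.

The facts we quote are collected in Section \ref{SecPrel}, and the proofs occupy
Section \ref{SecMain}.

\section{Preliminaries}\label{SecPrel}

For function fields we follow \cite{Stichtenoth}. Algorithms are deterministic and run on
a random access machine. \emph{Quasi-linear} in $N$ means $N(\log N)^{O(1)}$ bit
operations. We use freely that multiplication, multipoint evaluation and interpolation of
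univariate polynomials take a quasi-linear number of field operations. The Hamming
distance is denoted by $d$.

Let $p$ be an odd prime, $K=\F_{p^2}$, and $T_j=K(x_0,\dots,x_j)$ with the equations
above.

\begin{lemma}\label{LemTower}
Let $j\geq 0$ and $n=2^j=[T_j:T_0]$.
\begin{enumerate}[(a)]
\item The genus of $T_j/K$ is less than $2n$.
\item For $0\leq i\leq j$ the pole divisor $(x_i)_\infty$ in $T_j$ has degree $n$, and
every pole of $x_i$ is a pole of $x_j$.
\item There is a set $\Omega\subseteq K^*$ with $2(p-1)$ elements such that, for
$\alpha\in\Omega$, the equation $y^2=(\alpha^2+1)/2\alpha$ has two distinct roots, both
in $\Omega$. Hence the zero of $x_0-\alpha$ splits completely in $T_j$, and all the $x_i$
take values in $\Omega$ at the $n$ places above it.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) and (b) see \cite[Section 2]{NOQ}. Item (c) is proved in \cite{GSR}, with
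$\Omega$ the set of roots of $\sum_{i}\binom{(p-1)/2}{i}^2X^{4i}$.
\end{proof}

\begin{remark}\label{RemCartier}
Let $\kappa=p^{2e}$ with $e\geq1$, and let $\Car$ be the $2e$-th iterate of the Cartier
operator on the differentials of $T_j$ (see \cite[Section 3]{Couvreur}). It is
$K$-linear. At a place $Q$ with local parameter $z$ it is given by:
\begin{equation}\label{EqCartier}
\Car\Big(\sum_r a_rz^r\,dz\Big)=\sum_r a_{\kappa(r+1)-1}^{1/\kappa}\,z^r\,dz .
\end{equation}
Thus $v_Q(\xi)\geq -m$ implies $v_Q(\Car\xi)\geq-\lceil m/\kappa\rceil$, for $m\geq 0$.
If $Q$ is rational then the $a_r$ lie in $K$, and the exponent $1/\kappa$ can be omitted.
In particular $\Car$ preserves residues at rational places.
\end{remark}

We also need expander graphs and a fast interpolation algorithm.

\begin{theorem}\label{ThExpander}
For every $\lambda>0$ there is an integer $\Delta$ with the following property. For every
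perfect square $M$ one can compute in quasi-linear time permutations
$\pi_1,\dots,\pi_\Delta$ of $\{1,\dots,M\}$ such that every function
$f:\{1,\dots,M\}\to\bits$, with mean $\bar f$, satisfies:
$$\sum_{v=1}^M\Big(\frac1\Delta\sum_{i=1}^\Delta f(\pi_i(v))-\bar f\Big)^2\leq\lambda M .$$
\end{theorem}

\begin{proof}
The Margulis-Gabber-Galil graph on $M$ vertices is defined by eight explicit
permutations. Its averaging operator has norm at most $5\sqrt2/8<1$ on functions of mean
zero \cite[Section 8]{HLW}. Take a power of this graph.
\end{proof}

\begin{theorem}\label{ThInterp}
Fix $s$. Let $F$ be a field, let $(\alpha_e;u_{e,0},\dots,u_{e,s})\in F^{s+2}$ for
$1\leq e\leq m$, and let $D_0,\dots,D_s$ be positive integers with sum $D>m$. Using a
number of field operations quasi-linear in $D$, one can find polynomials
$U_0,\dots,U_s$, not all zero, with $\deg U_i<D_i$ and
$\sum_iU_i(\alpha_e)u_{e,i}=0$ for all $e$. The $\alpha_e$ need not be distinct.
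\end{theorem}

\begin{proof}
A solution exists by counting unknowns. One is therefore found among the rows of a
minimal interpolation basis for the shift $(D-D_i)_i$, and such a basis is computed
within the stated time in \cite{JNSV}.
\end{proof}

\section{Codes with gap $O(1/\log q)$}\label{SecMain}

We first state the main theorem and the two technical results on which it rests. We then
deduce the theorem from them. They are proved in Subsections \ref{SubsecAG} to
\ref{SubsecSketch2}.

\begin{theorem}\label{ThMain}
Let $0<\tau<\delta<1$ be rational numbers. There is a constant $c=c(\delta,\tau)$ such
that, for all integers $q\geq2$ and $N\geq c\log q$, there is a code of length $N$ over an
alphabet with $q$ letters with the following properties.
\begin{enumerate}[(i)]
\item Distinct codewords are at distance greater than $\delta N$.
\item The rate is at least $1-\delta-c/\log q$.
\item Every word is within distance $\tau N$ of at most $c$ codewords.
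\item Given $q$ and $N$, and with no precomputed data, one can encode a message, and one
can list the messages whose codewords are within distance $\tau N$ of a given word, in
$O(N(\log N\cdot\log q)^{c})$ operations.
\end{enumerate}
\end{theorem}

Taking $\tau=\delta/2$ we get:

\begin{corollary}\label{CorMain}
Fix a rational $\delta\in(0,1)$. For every $\varepsilon\in(0,1)$ there is an alphabet of
size $2^{O(1/\varepsilon)}$ over which there are codes of every large length $N$, with
distance greater than $\delta N$ and rate at least $1-\delta-\varepsilon$. They are
encoded, and decoded from $\delta N/2$ errors, in $N(\varepsilon^{-1}\log N)^{O(1)}$
operations.
\end{corollary}

The first technical result provides the layers.

\begin{theorem}\label{ThAG}
Let $p$ be an odd prime, $K=\F_{p^2}$ and $1\leq k<N$. There is a linear map
$A:K^k\to K^{N-k}$ such that the code $\{(u,Au)\,|\,u\in K^k\}$ has minimum distance at
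least:
$$N-k-7\left\lceil \frac{N}{p-1}\right\rceil .$$
The vector $Au$ is computed from $p$, $N$ and $u$ in $N(p\log N)^{O(1)}$ operations.
\end{theorem}

The second provides the sketch $h$, and an auxiliary code $E$ to start the decoding.

\begin{theorem}\label{ThSketch}
Let $0<\tau<\rho<1$ be rational numbers. There are integers $b$ and $\ell$ such that,
with $B=\bits^b$, for all large $N$ there are maps:
$$h:B^N\to\bits^{\lfloor\rho bN\rfloor},\qquad\qquad E:\bits^N\to B^N$$
with the following properties.
\begin{enumerate}[(i)]
\item For all $y$ and $z$, the set $\{x\,|\,h(x)=z,\ d(x,y)\leq\tau N\}$ has at most
$\ell$ elements.
\item If $h(x)=h(x')$ and $x\neq x'$, then $d(x,x')>\tau N$.
\item For all $y$, the set $\{z\,|\,d(E(z),y)\leq\tau N\}$ has at most $\ell$ elements.
\end{enumerate}
The maps $h$ and $E$, and the sets in (i) and (iii), are computed in quasi-linear time.
\end{theorem}

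\begin{proof}[Proof of Theorem \ref{ThMain}]
Choose rationals with $\tau<\tau'<\rho<\delta$, and let $b,\ell,h,E$ be given by Theorem
\ref{ThSketch} for the pair $(\tau',\rho)$. Constants below depend only on $\delta$ and
$\tau$. By enlarging $c$ we may assume that $N$ is large and $N\geq\log q$.

For a prime $p$ put $\mu(p)=\lceil 2\log p/b\rceil$, and represent the elements of
$\F_{p^2}$ by distinct elements of $B^{\mu(p)}$. A word $y\in\F_{p^2}^N$ then consists of
$\mu(p)$ \emph{rows}, each in $B^N$. Let $H(y)$ be the concatenation of the images of
these rows under $h$. It has at most $\rho(2\log p+b)N$ bits.

\medskip\noindent
\texttt{Step 1: the alphabet.} Since $\rho<\delta$, there is an integer $\nu\geq2$ with
$7/(\nu^2-1)<(1-\delta)/2$ and:
\begin{equation}\label{EqRoom}
\rho\,(2\log(8p)+b)\leq\delta\,(2\log p-1)\qquad\mbox{for all }p\geq\nu^2 .
\end{equation}
For $i\geq1$ let $p_i$ be the least prime greater than $(\nu+i)^2$. By Bertrand's
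postulate $p_i<2(\nu+i)^2$, and so $p_{i+1}<8p_i$. Put
$\mu_0=\lceil2\log p_1+b\rceil$ and $q'=q/2^{b\mu_0}$. If $q'<p_1^2$ then $q$ is
bounded, and for $c$ large a code with one word satisfies the theorem.

Otherwise let $t\geq 1$ be maximal with $p_1^2\cdots p_t^2\leq q'$, and put
$X=\sqrt{q'}/(p_1\cdots p_t)$. Then $X<p_{t+1}$. If $X\geq2\nu^2$, replace $p_{t+1}$ by
the largest prime not exceeding $X$, which is greater than $X/2$, and increase $t$ by one.
In either case we have primes $p_1,\dots,p_t$ greater than $\nu^2$, with
$p_{i+1}<8p_i$ and $q'/(4\nu^4)\leq p_1^2\cdots p_t^2\leq q'$. Hence, for some constants
$c_1$ and $c_2$:
\begin{equation}\label{EqSums}
\log q-c_1\leq\sum_{i=1}^t2\log p_i\leq\log q,\qquad\qquad
\sum_{i=1}^t\frac{\log p_i}{p_i-1}\leq c_2 .
\end{equation}
Moreover $t\leq\log q$ and $p_i=O(\log^2q)$. Write $K_i=\F_{p_i^2}$. The set:
$$\Sigma=B^{\mu_0}\times K_1\times\cdots\times K_t$$
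has at most $q$ elements, and we embed it in the alphabet by mixed radix notation.

\medskip\noindent
\texttt{Step 2: the code.} For $1\leq i\leq t$ put:
$$r_i=\lfloor\delta N\rfloor+1+7\left\lceil\frac{N}{p_i-1}\right\rceil,\qquad\qquad
k_i=N-r_i .$$
The choice of $\nu$ gives $k_i\geq1$. Let $A_i:K_i^{k_i}\to K_i^{r_i}$ be the map of
Theorem \ref{ThAG}. Its graph $C_i$ has minimum distance greater than $\delta N$.

Let $i<t$ and $y\in K_{i+1}^N$. By (\ref{EqRoom}), the string $H(y)$ has at most
$\delta(2\log p_i-1)N\leq r_i\lfloor2\log p_i\rfloor$ bits. Storing
$\lfloor2\log p_i\rfloor$ bits in each coordinate, we regard it as an element of
$K_i^{r_i}$.

A message is a tuple $(u_1,\dots,u_t)$ with $u_i\in K_i^{k_i}$. Define the layers
$y_i\in K_i^N$ from the top down:
\begin{equation}\label{EqLayers}
y_t=(u_t,\,A_tu_t),\qquad\qquad y_i=(u_i,\,A_iu_i+H(y_{i+1}))\quad\mbox{for }1\leq i<t .
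\end{equation}
Finally pad $H(y_1)$ with zeros to $\mu_0N$ bits, cut it into $\mu_0$ strings of $N$
bits, and apply $E$ to each. This gives the $\mu_0$ rows of a word
$y_0\in(B^{\mu_0})^N$. The codeword is $(y_0,y_1,\dots,y_t)\in\Sigma^N$. By Theorems
\ref{ThAG} and \ref{ThSketch} it is computed within the time stated in (iv).

\medskip\noindent
\texttt{Step 3: distance and rate.} Take two distinct messages, and let $i$ be the largest
index with $u_i\neq u_i'$. By (\ref{EqLayers}) the layers above $i$ coincide. Hence
$y_i-y_i'$ is a non-zero word of $C_i$, and (i) follows. Since
$k_i\geq(1-\delta)N-8-7N/(p_i-1)$, the inequalities (\ref{EqSums}) show that the
logarithm of the number of messages is:
$$\sum_{i=1}^t2k_i\log p_i\;\geq\;(1-\delta)N\log q-c_1N-8\log q-14c_2N .$$
As $\log q\leq N$, item (ii) holds for $c\geq c_1+8+14c_2$.

\medskip\noindent
\texttt{Step 4: decoding.} Replace each received letter outside $\Sigma$ by a fixed letter
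of $\Sigma$. This does not increase the distance to any codeword. Split the resulting word
into rows. Theorem \ref{ThSketch}(iii), applied to the $\mu_0$ rows of layer $0$, gives at
most $\ell^{\mu_0}$ candidates for $H(y_1)$. For each candidate we grow a tree.

List the rows of layer $1$, then those of layer $2$, and so on. There are at most
$2\log q$ of them. A node of depth $m$ is a guess for the first $m$ rows. Its \emph{error
set} $S$ consists of the positions where at least one guessed row differs from the
received one. We keep only nodes with $|S|\leq\tau N$.

Each node prescribes the value of $h$ on the next row. In layer $1$ this value is read from
the candidate for $H(y_1)$. When all rows of a layer $y_i=(u,v)$ with $i<t$ have been
guessed, (\ref{EqLayers}) gives $H(y_{i+1})=v-A_iu$. (If the rows do not represent a word
over $K_i$, or $v-A_iu$ does not represent a string of the right length, the node has no
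children.) The children of a node are obtained by computing the set of Theorem
\ref{ThSketch}(i) and keeping the rows for which the new error set has at most $\tau N$
elements. Every codeword within distance $\tau N$ of the received word appears as a node
of full depth in one of the trees.

We bound the width of a tree by the argument used for interleaved codes in \cite{GGR}.
Suppose that a node with error set $S$ has two distinct children, with error sets $S'$ and
$S''$. Their new rows have the same image under $h$, and they agree outside $S'\cup S''$.
Since $S\subseteq S'$, Theorem \ref{ThSketch}(ii) gives:
$$\tau'N<|S'\cup S''|\leq\tau N+|S''\setminus S| .$$
So whenever a node has more than one child, each child adds more than $(\tau'-\tau)N$
positions to the error set. This happens at most $\tau/(\tau'-\tau)$ times along a path.
Hence the trees together have at most $\ell^{\mu_0+\tau/(\tau'-\tau)}$ nodes of each
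depth, a number independent of $q$ and $N$. This proves (iii).

To finish, read the message off each node of full depth, encode it, and keep it if its
codeword is within distance $\tau N$ of the original received word. There are $O(\log q)$
nodes in all, and (iv) follows.
\end{proof}

\begin{remark}
Lists are needed in this construction even when $\tau=\delta/2$. If $h(x)$ determined $x$
from any word within distance $\delta N/2$, the fibers of $h$ would have relative distance
$\delta-o(1)$. The Singleton bound would then force $\rho\geq\delta$, and (\ref{EqRoom})
would fail. The quality of the tower enters through the second sum in (\ref{EqSums}).
Layers on the Gilbert-Varshamov bound would each lose about $h_2(\delta)$ bits per letter,
and the total loss would be unbounded.
\end{remark}

\subsection{Systematic codes on the tower.}\label{SubsecAG}

Here we prove Theorem \ref{ThAG}. A quasi-linear encoder on a wild optimal tower is given
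in \cite{Li1}. We need a systematic encoder for every length, with polynomial dependence
on $p$ and no preprocessing, so we give a direct construction. Polynomials in
$x_1,\dots,x_j$ are easy to evaluate, but they have about $j$ times too many poles. The
Cartier operator removes the excess and keeps the residues.

\begin{proof}[Proof of Theorem \ref{ThAG}]
Let $j\geq0$ be minimal with $2(p-1)2^j\geq N$, and put $n=2^j$. Then
$n\leq\lceil N/(p-1)\rceil$. List the places of $T_j$ over $\Omega$ fiber by fiber, and let
$Q_1,\dots,Q_N$ be the first $N$. Let $I\subseteq\Omega$ be the set of values of $x_0$ at
$Q_1,\dots,Q_k$, and let $D$ be the sum of all places over $I$. Then $\deg D<k+n$. Let
$\kappa$ be the least power of $p^2$ greater than $j+1$, and let $\Car$ be as in Remark
\ref{RemCartier}.

\medskip\noindent
\texttt{Step 1: interpolation.} Let $V_j$ be the span of the products
$x_1^{e_1}\cdots x_j^{e_j}$ with $e_i\in\bits$. For $j\geq1$ an element of $V_j$ has the
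form:
\begin{equation}\label{EqSplit}
f=f'+x_jf'',\qquad f',f''\in V_{j-1}.
\end{equation}
Let $\alpha\in\Omega$. Above each place of $T_{j-1}$ over $\alpha$ there are two places of
$T_j$, at which $x_j$ takes opposite non-zero values. So prescribing $f$ on the fiber over
$\alpha$ is equivalent to prescribing $f'$ and $f''$ on the fiber at level $j-1$. By
induction, any given values on the fiber are taken by a unique $f\in V_j$, which is found
in $O(n(j+1))$ operations in $K$.

Given $u\in K^k$, assign the value $u_e$ to $Q_e$ for $e\leq k$, and the value $0$ to the
other places of $D$. For $\alpha\in I$ let $f_\alpha\in V_j$ take these values on the
fiber over $\alpha$. Define:
$$\xi=\sum_{\alpha\in I}f_\alpha\,\frac{dx_0}{x_0-\alpha},\qquad\qquad\omega=\Car\xi .$$

\medskip\noindent
\texttt{Step 2: the code.} Put $G=\sum_{i=0}^j(x_i)_\infty$. By Lemma \ref{LemTower} it
has degree $(j+1)n$, and its support has degree at most $n$ and contains no place over
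$\Omega$. The differential $dx_0/(x_0-\alpha)$ is logarithmic, so its poles are simple and
lie at zeros or poles of $x_0-\alpha$. Hence the poles of $\xi$ are bounded by $D+G$. By
Remark \ref{RemCartier}, those of $\omega$ are bounded by $D+G'$, where
$G'=\lceil G/\kappa\rceil$ and:
$$\deg G'\leq\frac{(j+1)n}{\kappa}+n\leq2n .$$
Define a word $w\in K^N$, depending linearly on $u$, by:
$$w_e=\left\{\begin{array}{ll}
\mathrm{res}_{Q_e}\,\omega&\quad\mbox{if }x_0(Q_e)\in I\\\noalign{\medskip}
(\omega/dx_0)(Q_e)&\quad\mbox{if }x_0(Q_e)\notin I .
\end{array}\right.$$
As $\Car$ preserves residues at rational places, $w$ takes the assigned values over $I$.
In particular $w=(u,Au)$ for a linear map $A$.

If $u\neq0$ then $\omega\neq0$, and every $Q_e$ with $w_e=0$ lies in the support of the
effective divisor $(\omega)+D+G'$. Its degree is less than $4n+(k+n)+2n$. So $w$ has more
than $N-k-7n$ non-zero coordinates.

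\medskip\noindent
\texttt{Step 3: evaluation.} Let $\beta\in\Omega\setminus I$. The function $z=x_0-\beta$
is a local parameter at every place $Q$ over $\beta$. By (\ref{EqCartier}), the value
$(\omega/dx_0)(Q)$ is the coefficient of $z^{\kappa-1}$ in the expansion at $Q$ of:
$$\sum_{\alpha\in I}\frac{f_\alpha}{z+\beta-\alpha}.$$
So we may compute in $K[z]/(z^\kappa)$. The expansion of $x_i$ depends only on the place
of $T_i$ below $Q$. It is obtained from that of $x_{i-1}$ by an inversion and a square root
of a unit, in $O(\kappa^2)$ operations once its constant term is known. There are fewer
than $2n$ such expansions for each $\beta$. Applying (\ref{EqSplit}) recursively, we get
the expansions of $f_\alpha$ at all places over $\beta$ with $O(n(j+1))$ ring operations.
Summing over $\alpha$ and $\beta$ gives $O(p^2n(j+1)\kappa^2)$ operations in $K$, where
$\kappa\leq p^2(j+1)$. The field $K$, the set $\Omega$ and a table of square roots are
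found by exhaustive search in time $p^{O(1)}$.
\end{proof}

\subsection{Sketches: first part.}\label{SubsecSketch1}

The proof of Theorem \ref{ThSketch} adapts to cosets a construction of Guruswami and Rudra
\cite{GR}. It has three ingredients: a folded Reed-Solomon outer code, a short inner code,
and the redistribution of symbols along an expander due to \cite{AEL}. (For other
quasi-linear list decoders of such codes see \cite{ST}.) In this subsection we build the
outer code.

\begin{definition}
A map $\varphi:X\to Y^n$ is \emph{$(\beta,\ell,\ell')$-recoverable} if:
\begin{enumerate}[(a)]
\item the images of distinct elements differ in more than $\beta n$ coordinates;
\item there is an algorithm which, given lists $Y_1,\dots,Y_n\subseteq Y$ of size at most
$\ell$, returns at most $\ell'$ elements of $X$, including every $x$ such that
$\varphi(x)_v\in Y_v$ for all but at most $\beta n$ indices $v$.
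\end{enumerate}
\end{definition}

In the next proof, step 1 is the method of \cite{GW}, and its quasi-linear implementation
follows \cite{GHKS}. Step 2 is a deterministic form of the pruning of \cite{KRSW}; another
one is given in \cite{AHS}.

\begin{lemma}\label{LemFolded}
Let $0<\eta\leq1$ be rational and $\ell\geq1$. There are integers $m,\ell',n_0$ and a number
$\beta>0$ with the following property. Let $n\geq n_0$ and $n'=n+\lfloor\eta n\rfloor$. Let
$F$ be a finite field with $|F|>2mn$, given with a primitive element $\gamma$. Then there
is a $(\beta,\ell,\ell')$-recoverable map $(F^m)^n\to(F^m)^{n'}$ whose first $n$
coordinates reproduce its argument. Evaluation and recovery take $n(\log|F|)^{O(1)}$
operations.
\end{lemma}

\begin{proof}
Put:
$$s=\lceil8\ell/\eta\rceil,\qquad m=\lceil16s/\eta\rceil,\qquad\beta=\frac{\eta}{16s},
\qquad\ell'=2\ell^s,\qquad k=mn .$$
Identify an element of $(F^m)^n$ with the polynomial $f$ of degree less than $k$ whose
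values at $1,\gamma,\dots,\gamma^{k-1}$ are its entries. Map it to the $n'$ blocks
$(f(\gamma^{vm}),\dots,f(\gamma^{vm+m-1}))$, $0\leq v<n'$. A non-zero $f$ vanishes on at
most $n-1$ blocks. So it is non-zero on more than $\eta n\geq\beta n'$ blocks, which proves
(a). Now let lists be given. Call $f$ \emph{admissible} if at most $\beta n'$ of its blocks
are missing from their lists.

\medskip\noindent
\texttt{Step 1: an affine space containing the admissible polynomials.} Put
$D=\lceil2\ell k/s\rceil\leq\eta k/4+1$. We look for polynomials $U_0,\dots,U_{s-1}$ of
degree less than $D$, and $U_s$ of degree less than $D+k$, not all zero, with:
$$U_s(\gamma^{vm+e})+\sum_{i=0}^{s-1}U_i(\gamma^{vm+e})\,z_{e+i}=0$$
for every block $v$, every $(z_0,\dots,z_{m-1})$ in its list, and $0\leq e\leq m-s$. There
are at most $2\ell k$ conditions, so Theorem \ref{ThInterp} applies. For an admissible $f$,
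the polynomial:
\begin{equation}\label{EqFunctional}
U_s(X)+\sum_{i=0}^{s-1}U_i(X)f(\gamma^iX)
\end{equation}
has degree less than $D+k$. For large $n$, the number of its zeros is at least:
$$(1-\beta)n'(m-s)\geq(1-\eta/8)(1+\eta)k-m\geq(1+3\eta/4)k-m\geq D+k .$$
Hence it is zero.

If $U_0=\dots=U_{s-1}=0$, or if the largest power of $X$ dividing all of them does not
divide $U_s$, then no $f$ is admissible. Otherwise divide all the $U_i$ by that power. Now
$\Lambda(Y)=\sum_{i<s}U_i(0)Y^i$ is non-zero. Write $f=\sum f_rX^r$. The coefficient of
$X^r$ in (\ref{EqFunctional}) is $\Lambda(\gamma^r)f_r$ plus an affine function of
$f_0,\dots,f_{r-1}$. We have $\Lambda(\gamma^r)=0$ for at most $s-1$ values of $r<k$. Take
these $f_r$ as free parameters, and determine each of the others by setting the coefficient
of $X^r$ equal to zero. This defines an affine space $W$, of dimension less than $s$, that
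contains every admissible $f$.

For given parameters, $f$ is found by divide and conquer. One computes the first half of
the coefficients, adds their contribution to the remaining equations by $s$ polynomial
multiplications, and computes the second half. So a quasi-linear number of operations gives
a point of $W$, a basis of its direction space $V$, and their values on all blocks.

\medskip\noindent
\texttt{Step 2: pruning.} Let $J=\lfloor\eta n/s\rfloor$. We build disjoint sets of blocks
$I_1,\dots,I_J$, all empty at first. Denote by $V_i$ the subspace of $V$ that vanishes on
the blocks of $I_i$. Take the blocks $v$ in turn. Put $v$ into the first $I_i$ for which
$V_i$ does not vanish on $v$, and discard $v$ if there is none. This rule preserves the
inclusions $V_1\subseteq\dots\subseteq V_J$, so $i$ is found by binary search.

Each insertion lowers $\dim V_i$, hence $|I_i|<s$. At the end every element of $V_J$
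vanishes on all discarded blocks, and so it is non-zero on fewer than $sJ\leq\eta n$
blocks. Therefore $V_J=0$, and all the $V_i$ are zero.

It follows that for each $i$ at most $\ell^s$ elements of $W$ agree with the lists on all
blocks of $I_i$. Their parameters are found with $O(1)$ field operations. An admissible $f$
misses at most $\beta n'\leq\eta n/(8s)\leq J/2$ lists, so it is found for at least $J/2$
indices $i$. We sort the parameter vectors, and return the elements that were found at
least $J/2$ times. There are at most $2\ell^s$ of them.
\end{proof}

The blocks in this lemma have at least $\log n$ bits. Applying it twice makes them short
enough for exhaustive search.

\begin{proposition}\label{PropOuter}
Let $0<\eta\leq1$ be rational and $\ell\geq1$. There are $\beta>0$ and $\ell'$ such that the
following holds for every fixed integer $b\geq1$. For all large $L$ there are a multiple
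$w=\Theta(\log\log L)$ of $b$, an integer $n$ with $L\leq nw\leq(1+\eta)L$, and a
$(\beta,\ell,\ell')$-recoverable map:
$$\varphi:\bits^L\to(\bits^w)^n .$$
The first $\lceil L/w\rceil$ coordinates of $\varphi(x)$ are $x$ padded with zeros.
Evaluation and recovery take time quasi-linear in $L$.
\end{proposition}

\begin{proof}
Let $m_1,\beta_1,\ell_1$ be given by Lemma \ref{LemFolded} for $(\eta/4,\ell)$, and
$m_2,\beta_2,\ell'$ for $(\eta/4,\ell_1)$. Put $\beta=\beta_1\beta_2$. None of these depends
on $b$. Let $a_1=b\lceil\log\log L\rceil$ and $w=m_1a_1$, and let $a_2$ be the least
multiple of $w$ greater than $\log L$. The fields $F_i=\F_{2^{a_i}}$ have at most
$2^wL=L(\log L)^{O(1)}$ elements. So they can be constructed, with primitive elements, by
exhaustive search.

Pad $x$ with zeros and cut it into $n_2=\lceil L/(m_2a_2)\rceil$ elements of $F_2^{m_2}$.
Apply Lemma \ref{LemFolded} over $F_2$. Cut each resulting block into $n_1=m_2a_2/w$
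elements of $F_1^{m_1}$, and apply the lemma over $F_1$ to it. For large $L$ both $n_1$ and
$n_2$ are large, and $2m_1n_1<\log L\leq|F_1|$ and $2m_2n_2\leq L<|F_2|$. Reorder the
coordinates so that $x$ comes first. The total length is at most
$(1+\eta/4)^2(L+m_2a_2)\leq(1+\eta)L$ bits.

Two distinct images differ in more than a fraction $\beta_2$ of the large blocks, and
within each of these in more than a fraction $\beta_1$ of the coordinates. This gives (a).
If at most a fraction $\beta_1\beta_2$ of the lists are wrong, then at most a fraction
$\beta_2$ of the large blocks have more than a fraction $\beta_1$ of wrong lists. So we
recover each large block, obtaining lists of size at most $\ell_1$, and then recover $x$.
This gives (b).
\end{proof}

\subsection{Sketches: second part.}\label{SubsecSketch2}

The inner code, together with its cosets, is described by a coloring.

\begin{lemma}\label{LemColor}
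Let $0<\sigma<\rho'<1$ be rational, and let $a$ and $\ell_0$ be integers greater than
$4/(\rho'-\sigma)$. Regard a string of $w=ar$ bits as a word of $r$ \emph{digits} in
$\bits^a$. For large $r$ one can compute, in time $2^{O(w)}$, a coloring of these words
with at most $2^{\lfloor\rho'w\rfloor}$ colors such that:
\begin{enumerate}[(a)]
\item a ball of radius $\sigma r$ contains at most $\ell_0$ words of each color;
\item distinct words of the same color are at distance greater than $\sigma r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\epsilon=(\rho'-\sigma)/4$. A ball of radius $\sigma r$ has
$V\leq2^r2^{\sigma w}\leq2^{(\sigma+\epsilon)w}$ elements. Color the words independently
and uniformly with $Z=2^{\lceil(\sigma+3\epsilon)w\rceil}$ colors. Count the pairs formed
by a ball and a monochromatic subset of it with $\ell_0+1$ elements. Their expected number
is at most:
$$2^wV^{\ell_0+1}Z^{-\ell_0}\leq2^{2w-2\epsilon\ell_0w}<1 .$$
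The method of conditional expectations finds a coloring with no such pair in time
$2^{O(w)}$. This gives (a). Each word now has at most $\ell_0-1$ other words of its color
within distance $\sigma r$. A greedy choice of a second color, out of $\ell_0$, separates
it from all of them. Taking pairs of colors gives (b), and
$\ell_0Z\leq2^{\lfloor\rho'w\rfloor}$ for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThSketch}]
The constants are chosen in the following order. Take rationals
$\tau<\sigma<\rho'<\rho$, and put $\eta=(\rho-\rho')/2$ and
$\theta=\lceil1/(1-\rho')\rceil$. Take $a\geq2\theta$ and $\ell_0$ as in Lemma
\ref{LemColor}. Proposition \ref{PropOuter}, applied to $(\eta,\ell_0)$, gives $\beta$ and
an output list size, which we call $\ell$. Take $\Delta$ from Theorem \ref{ThExpander} with
$\lambda=\beta(\sigma-\tau)^2/12$, and put $b=a\Delta$. An element of $B$ thus consists of
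$\Delta$ digits.

\medskip\noindent
\texttt{Step 1: spreading the errors.} Let $M$ be the least perfect square with $M\geq N$,
so that $M=N+O(\sqrt N)$, and put $L=bM$. Words of $B^N$ are extended by zeros to $B^M$.
For $x\in B^M$ and $1\leq v\leq M$, the \emph{cell} $v$ of $x$ is the sequence of $\Delta$
digits whose $i$-th term is the $i$-th digit of $x_{\pi_i(v)}$. Writing the cells one after
the other defines a bijection $\Pi:B^M\to\bits^L$.

Let $x,y\in B^M$ with $d(x,y)\leq\tau N+M-N$, and let $w$ be a multiple of $b$. Cut $\Pi x$
and $\Pi y$ into pieces of $w$ bits. Call a piece \emph{bad} if the two strings differ there
in more than a fraction $\sigma$ of the digits. We claim that for large $N$:
\begin{equation}\label{EqBad}
\mbox{at most }\ \frac{\beta L}{3w}\ \mbox{ pieces of full length are bad.}
\end{equation}
Let $f$ be the indicator function of the positions where $x$ and $y$ differ. For large $N$
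its mean is at most $(\tau+\sigma)/2$. The fraction of differing digits in cell $v$ is at
most $\frac1\Delta\sum_if(\pi_i(v))$. A bad piece consists of $w/b$ cells, on which this
quantity has average greater than $\sigma$. By convexity these cells contribute at least
$(w/b)(\sigma-\tau)^2/4$ to the sum in Theorem \ref{ThExpander}. That sum is at most
$\lambda M$, and (\ref{EqBad}) follows.

\medskip\noindent
\texttt{Step 2: the map $h$.} Let $\varphi$, $w$, $n$ be given by Proposition
\ref{PropOuter} for the length $L$, and color $\bits^w$ by Lemma \ref{LemColor}. For
$x\in B^N$, let $h(x)$ consist of the colors of the first $\lceil L/w\rceil$ coordinates of
$\varphi(\Pi x)$, followed by the remaining coordinates in full. For large $N$ this takes at
most $\rho'(L+w)+\eta L\leq\rho bN$ bits, and we pad with zeros.

Suppose that $h(x)$ and a word $y$ with $d(x,y)\leq\tau N$ are given. For each of the first
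$\lceil L/w\rceil$ coordinates, list the strings of the prescribed color that differ from
the corresponding piece of $\Pi y$ in at most a fraction $\sigma$ of the digits. (A last
incomplete piece is padded with zeros.) There are at most $\ell_0$ such strings. The other
coordinates are known. By (\ref{EqBad}), at most $\beta L/(3w)+1\leq\beta n$ lists miss the
correct value. The recovery algorithm therefore returns at most $\ell$ strings, among them
$\Pi x$. Testing each of them gives the set in (i).

Now suppose that $h(x)=h(x')$ and $d(x,x')\leq\tau N$. By Lemma \ref{LemColor}(b), the
strings $\Pi x$ and $\Pi x'$ agree on every piece of full length that is not bad. So
$\varphi(\Pi x)$ and $\varphi(\Pi x')$ differ in at most $\beta n$ coordinates, and $x=x'$.
This proves (ii).

\medskip\noindent
\texttt{Step 3: the map $E$.} Put $L_0=\lfloor L/(2\theta)\rfloor$, which is at least $N$.
Let $\varphi_0$, $w_0$, $n_0$ be given by Proposition \ref{PropOuter} for the length $L_0$.
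Color $\bits^{\theta w_0}$ by Lemma \ref{LemColor}. Some color class has at least
$2^{(1-\rho')\theta w_0}\geq2^{w_0}$ elements. Fix an injection $\iota$ of $\bits^{w_0}$
into that class.

Given $z\in\bits^N$, pad it to $L_0$ bits, apply $\varphi_0$, and apply $\iota$ to each
coordinate. The result has $\theta w_0n_0\leq2\theta L_0\leq L$ bits. Pad it to $L$ bits,
apply $\Pi^{-1}$, and keep the first $N$ letters. This is $E(z)$.

If $d(E(z),y)\leq\tau N$, then the word before truncation is within distance $\tau N+M-N$
of $y$. By (\ref{EqBad}) with $w=\theta w_0$, the number of bad pieces is at most:
$$\frac{\beta L}{3\theta w_0}\leq\frac{2\beta(L_0+1)}{3w_0}\leq\beta n_0 .$$
Lemma \ref{LemColor}(a) gives a list of at most $\ell_0$ values for each coordinate of
$\varphi_0$, and the list contains the correct value unless the piece is bad. Recovery and
testing give the set in (iii).

Finally, $w$ and $w_0$ are $O(\log\log N)$. So each coloring, and each search within one
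piece, takes $(\log N)^{O(1)}$ operations, and all the algorithms are quasi-linear.
\end{proof}

\subsection{Comparison of alphabet sizes}

The table lists the alphabet size that gives gap $\varepsilon$ at a fixed relative distance
$\delta$. The last column is the time, as a function of $N$, to correct errors up to about
half the designed distance.

$$\begin{array}{|l|c|c|}\hline
\mbox{Codes}&\mbox{Alphabet size}&\mbox{Decoding time}\\\hline
\mbox{Optimal towers}&O(\varepsilon^{-2})&\mbox{quadratic or more}\\\hline
\mbox{Random linear codes}&2^{O(1/\varepsilon)}&\mbox{no polynomial bound known}\\\hline
\mbox{Guruswami-Indyk \cite{GI}}&2^{O(\varepsilon^{-4}\log(1/\varepsilon))}&\mbox{linear}\\\hline
\mbox{Roth-Skachek \cite{RS}}&2^{O(\varepsilon^{-3}\log(1/\varepsilon))}&\mbox{linear}\\\hline
\mbox{Corollary \ref{CorMain}}&2^{O(1/\varepsilon)}&\mbox{quasi-linear}\\\hline
\end{array}$$

\end{document}
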